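\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\title{The Limits of Vector Balancing in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ones}{\mathbf 1}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\herdisc}{\operatorname{herdisc}}
\newcommand{\hervec}{\operatorname{hervecdisc}}

\begin{document}
\maketitle

\begin{abstract}
The hereditary discrepancy of a matrix with $n$ columns is the largest
discrepancy of a subset of its columns. Bansal's algorithm finds a
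coloring whose discrepancy exceeds this quantity by at most a
logarithmic factor. We show that a loss is unavoidable. Assume that
Learning with Errors in dimension $s$, with polynomial modulus, requires
time $2^{s^{1-o(1)}}$. Then, for every $c<1/12$, no polynomial-time
algorithm finds a coloring of discrepancy at most $(\log n)^c$ times the
hereditary discrepancy, and none approximates the hereditary discrepancy
within this factor. To our knowledge, no factor above $2$ was previously
excluded. Without any assumption, we also show that the logarithmic
factor in Bansal's rounding of the semidefinite relaxation is necessary.

Both results use a tree in which parity forces an error at every level.
In the reduction, pseudorandom labels hide whether these errors can be
corrected. When the labels are truly random, we color every subset of
the columns using the signing criterion behind the Koml\'os theorem.
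\end{abstract}

\section{Introduction}

For $A\in\R^{m\times n}$ and $S\subseteq[n]$, let $A_S$ consist of the
columns indexed by $S$. The discrepancy and the hereditary discrepancy of
$A$ are
\[
 \disc(A)=\min_{x\in\{-1,1\}^n}\|Ax\|_\infty,
 \qquad
 \herdisc(A)=\max_{S\subseteq[n]}\disc(A_S).
\]
Discrepancy itself is NP-hard to approximate within any
factor~\cite{CNN11}. Hereditary discrepancy is the natural benchmark for
algorithms, since it controls the error of rounding an arbitrary
fractional vector~\cite{LSV86}. Bansal~\cite{Ban10} showed how to find in
polynomial time a coloring of discrepancy $O(\log(m+n))\herdisc(A)$.

Since then, the main existence theorems of the subject have been made
algorithmic one at a time. This was done for Spencer's
theorem~\cite{Ban10,LM15} and for Banaszczyk's theorem~\cite{BDGL19}.
Most recently, Guo, Fang, and Lu proved the Koml\'os
conjecture~\cite{GFL26a} and then gave a polynomial-time algorithm for
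it~\cite{GFL26b}. The Spencer, Beck--Fiala, and Koml\'os hypotheses are
all preserved by deleting columns. A single algorithm with discrepancy
$O(\herdisc(A))$ would therefore attain all three bounds, as well as
every future bound of this kind. Does such an algorithm exist? Can
$\herdisc(A)$ at least be estimated within a constant factor? The
strongest negative result we know is NP-hardness of approximation within
a factor $2-\epsilon$~\cite{AGH17}.

We answer both questions negatively, under the exponential form of the
Learning with Errors (LWE) assumption~\cite{Reg09}. Let $q$ be the least
prime with $q\ge s^{70}$. An \emph{LWE sample} for a uniform secret
$\mathbf t\in\Z_q^s$ is a pair
$(\mathbf a,\langle\mathbf a,\mathbf t\rangle+e)\in\Z_q^s\times\Z_q$.
Here $\mathbf a$ is uniform, and $e$ is a centered Gaussian of variance
$s$ rounded to the nearest integer.

\begin{hypothesis}\label{hyp:lwe}
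For every $\eta>0$, no randomized algorithm running in time
$2^{s^{1-\eta}}$ distinguishes $s^{O(1)}$ LWE samples from uniform pairs
with advantage $s^{-O(1)}$ for all large $s$.
\end{hypothesis}

The known attacks on these parameters take time $2^{\Omega(s)}$;
see~\cite{APS15} for a survey.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:lwe} and fix $0<c<1/12$. No randomized
polynomial-time algorithm performs either of the following tasks, with
probability at least $2/3$, for all large $n$ and all rational
$m\times n$ matrices $A$ with $m\le n^2$:
\begin{enumerate}
\item find $x\in\{-1,1\}^n$ with
$\|Ax\|_\infty\le(\log n)^c\herdisc(A)$;
\item output a number between $\herdisc(A)$ and $(\log n)^c\herdisc(A)$.
\end{enumerate}
\end{theorem}

The reduction is unconditional and is stated in
Proposition~\ref{prop:gap}. Hardness $2^{s^\delta}$ for a single
$\delta>6/7$ already gives the theorem with some $c>0$. We do not obtain
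NP-hardness, we do not treat the special case of $0/1$ matrices, and we
do not expect the exponent $1/12$ to be optimal.

Our second result needs no assumption. Let $\hervec(A)$ be defined like
$\herdisc(A)$, with signs replaced by unit vectors and with each row sum
measured in Euclidean norm. Bansal's analysis gives
$\disc(A)=O(\log(m+n))\hervec(A)$. It is natural to ask whether the
factor can be lowered to $O(\sqrt{\log m})$; see~\cite{Mat13,Nik13} for
the context of this question. It cannot.

\begin{theorem}\label{thm:vector}
For every $n=3^L$ with $L\ge1$, there is a real $n^4\times n$ matrix $A$
with $\hervec(A)\le11$ and $\disc(A)\ge\frac12\log_3n$.
\end{theorem}

\subsection{Overview}

Our reduction maps LWE samples to a matrix of large discrepancy, and
uniform samples to a matrix of small hereditary discrepancy. The second
requirement is the difficult one. An arbitrary subset of the columns may
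destroy any gadget, and it must still have a good coloring.

\paragraph{Forcing an error at every level.}
The columns are the leaves of a tree with $L$ levels, where
$L=(\log n)^{1-o(1)}$. Every subtree below the root has an odd number of
leaves, so no coloring balances it. Each level turns these imbalances
into an error vector. Polynomially many rows then suffice to add up the
errors of all levels, giving discrepancy $\Omega(L)$.

\paragraph{Hiding the obstruction.}
At each node, we combine the imbalances of the children with labels in
$\R^k$, where $k=s^{1+o(1)}$. Integer combinations of uniform labels are
fine enough to cancel the error. Labels made from LWE samples lie close
to a coarse lattice, and the error survives. Hiding the lattice has a
price, since a subset of the columns can have error $\sqrt k$ at a single
level. Moreover, the matrix must be smaller than $2^s$, so $L\le k$.
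We can therefore afford a total of only $o(L/\sqrt k)$ such errors.

\paragraph{Limiting the damage of a subset.}
A node that keeps almost all of its grandchildren can cancel errors on
its $k$ coordinates. To stop this, a subset must thin out the tree, and
the loss persists at all deeper levels. We let the coordinate sets of
the nodes overlap randomly. While many nodes share each coordinate,
exposing even a few coordinates forces the subset to give up many nodes.
This argument fails when only a few surviving nodes share each
coordinate. We let the number of nodes per coordinate decrease slowly
with the depth, so that no subset can stay long in that critical range.

\paragraph{Rounding down the tree.}
We round the subtree sums one depth at a time. After each rounding step,
integer combinations of labels cancel the error on all coordinates that
are not exposed. The rounding uses a strengthening of the Koml\'os bound
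for vectors supported on few coordinates, which we deduce from the
criterion in~\cite{GFL26a}.

\subsection{Related Work}

\paragraph{Algorithms for hereditary discrepancy.}
Matou\v sek, Nikolov, and Talwar~\cite{MNT20} approximate $\herdisc(A)$
within a factor $O(\log^{3/2}m)$ by a factorization norm. Dadush,
Nikolov, Talwar, and Tomczak-Jaegermann~\cite{DNTT18} extended both this
result and Bansal's algorithm to general norms, with polylogarithmic
losses. Theorem~\ref{thm:main} shows that, under
Hypothesis~\ref{hyp:lwe}, some power of the logarithm is needed in both
tasks. The algorithm of~\cite{GFL26b} has since been made much
faster~\cite{Li26,AC26}.

\paragraph{Lower bounds.}
Tree examples of Hoffman and of P\'alv\"olgyi separate hereditary
discrepancy from the determinant bound; see~\cite{Mat13,LN24}. Our trees
also add errors across levels, but spread the error of each level over
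all of its nodes. Vafa and Vaikuntanathan~\cite{VV25} used lattice
assumptions to prove average-case hardness for the binary perceptron and
for number partitioning. Those results do not concern the hereditary
benchmark.

\paragraph{Techniques.}
Replacing a uniform matrix by a lossy LWE matrix is a standard
cryptographic device~\cite{GKPV10}. Our Fourier argument for integer
combinations follows the approach of~\cite{KLP17,HR19}. We use the dyadic
rounding of Lov\'asz, Spencer, and Vesztergombi~\cite{LSV86}, and the
cosine-squared cutoff of Smirnov and Vershynin~\cite{SV26}.

\section{The Reduction}\label{sec:reduction}

\subsection{Tree and parameters}

Throughout, $s$ is large and $L$ is an integer with $\sqrt s\le L\le s$.
Implicit constants are absolute, and $o(1)$ refers to $s\to\infty$. Let
$k$ be the least power of $2$ with $k\ge s\log^4s$, and set
\[
 r=\lceil\log^2s\rceil,\qquad M=k^{50}+1,\qquad
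 B=\lceil L^{1/6}\rceil,\qquad T=M^{2L}.
\]
The root of our tree has depth $0$ and $T$ children. Every node $\nu$ of
depth $1,\ldots,L+1$ has $M$ children, written $\nu c$ for $c\in[M]$.
There are $T_j=TM^{j-1}$ nodes of depth $j\ge1$. The leaves have depth
$L+2$ and index the columns, so $n=M^{3L+1}$. A \emph{branch} is the
subtree of a node of depth $1$. For a vector $y$ indexed by leaves, we
write $y(\nu)$ for the sum of its entries below $\nu$.

For $1\le j\le L$, \emph{level} $j$ has $N_j$ coordinates. We choose
$N_j$ to be the power of $4$ for which $P_j=kT_j/N_j$ satisfies
$2^{B(2-j/L)}\le P_j<4\cdot2^{B(2-j/L)}$. Thus
\begin{equation}\label{eq:load}
 r\le2^B\le P_j\le2^{2B+2},\qquad
 P_{j'}\le4\cdot2^{-B(j'-j)/L}P_j\quad(j'\ge j).
\end{equation}
Let $H_j$ be the orthogonal Hadamard matrix of order $N_j$, with entries
$\pm N_j^{-1/2}$.

\subsection{Blocks, labels, and rows}

The input is a list $b_1,\ldots,b_M\in(q^{-1}\Z\cap[0,1))^k$. A
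\emph{uniform input} has independent uniform entries. An \emph{LWE input}
has entries
\[
 (b_c)_p\equiv
 \frac{\langle\mathbf a_c,\mathbf t_p\rangle+e_{cp}}q\pmod1,
\]
with independent uniform $\mathbf a_c,\mathbf t_p\in\Z_q^s$ and
independent rounded Gaussian errors $e_{cp}$.

\begin{algorithm}\label{alg:reduction}
Given $b_1,\ldots,b_M$, make the following choices independently.
\begin{enumerate}
\item For each level $j$, choose $rN_j/k$ uniform ordered $k$-subsets of
$[N_j]$, called \emph{blocks}. Let $\iota_\beta:\R^k\to\R^{N_j}$ place a
vector on the block $\beta$. Give each node $\nu$ of depth $j$ a uniform
block $\beta(\nu)$ from this list. We say that $\nu$ \emph{touches} the
coordinates of $\beta(\nu)$.

\item For each node $\nu$ of depth $1,\ldots,L+1$ and each $c\in[M]$,
choose a uniform $w_{\nu c}\in\{-1,0\}^k$. The \emph{label} of $\nu c$ is
$f_{\nu c}=b_c+w_{\nu c}\in[-1,1)^k$.

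\item Define the level matrices $F_j$ and the counter matrix $E$ by
\[
 F_jy=\sum_{\operatorname{depth}\nu=j}\ \sum_{c=1}^M
   y(\nu c)\,\iota_{\beta(\nu)}f_{\nu c},
 \qquad
 (Ey)_{j,\beta,c}=
 \sum_{\substack{\operatorname{depth}\nu=j\\ \beta(\nu)=\beta}}y(\nu c).
\]

\item Output the matrix $A$ consisting of the rows of all $H_jF_j$, the
rows of $k^{-10}E$, and $nL^{3L}$ \emph{mixed rows}. A mixed row is a sum
of one uniformly chosen row of each $H_jF_j$, with uniform signs.
\end{enumerate}
\end{algorithm}

The matrix $A$ is rational, has at most $n^2$ rows, and is constructed in
time $n^{O(1)}=2^{O(L\log s)}$. Each column of $F_j$ has at most $k$
nonzero entries, all in $[-1,1]$. Each column of $E$ has $L$ ones. For
every $y$,
\begin{equation}\label{eq:row-bound}
 \|Ay\|_\infty\le\sum_{j=1}^L\|H_jF_jy\|_\infty+k^{-10}\|Ey\|_\infty.
\end{equation}

\begin{proposition}\label{prop:gap}
Each of the following holds with probability $1-o(1)$.
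\begin{enumerate}
\item For an LWE input, $\disc(A)\ge L/40$.
\item For a uniform input, $\herdisc(A)\le\sqrt s\,L^{5/12}\log^4s$.
\end{enumerate}
\end{proposition}

\subsection{Three tools}

The first lemma says that a set of coordinates is hard to avoid. The
\emph{density} of $U\subseteq[N]$ is $|U|/N$. A node touches $U$ if it
touches some coordinate in $U$.

\begin{lemma}\label{lem:blocks}
With probability $1-o(1)$, the following hold at every level $j$.
\begin{enumerate}
\item Let $\Pi$ be a set of nodes of depth $j-1$ whose children form a
fraction $a$ of all nodes of depth $j$, where $aP_j\ge r$. Let
$U\subseteq[N_j]$ have density $\varphi\ge k^{-4}$. Then at least a
fraction $\min\{\varphi k,1\}/8$ of these children touch $U$.
\item No coordinate is touched by five nodes of depth $j$ in one branch.
\end{enumerate}
\end{lemma}

The second lemma describes what uniform labels generate. Put
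$\epsilon=\lfloor q/k^2\rfloor/q$, so that
$1/(2k^2)\le\epsilon\le1/k^2$. We write $\mathbf e_p$ for a standard
basis vector.

\begin{lemma}\label{lem:labels}
There is an absolute constant $\gamma\in(0,1/2)$ such that, for a uniform
input, the following hold with probability $1-o(1)$. Let $\nu$ be any
node of depth $1,\ldots,L+1$, and let $\Gamma\subseteq[M]$ be any set
with $|\Gamma|\ge(1-\gamma)M$.
\begin{enumerate}
\item For each $p\in[k]$, there is $x\in\Z^\Gamma$ with $\sum_cx_c=0$,
$\sum_cx_cf_{\nu c}=\epsilon\mathbf e_p$, and $\|x\|_1\le k^2$.
\item There is $h\in\R^\Gamma$ with $\sum_ch_c=1$,
$\sum_ch_cf_{\nu c}=0$, and $\|h\|_\infty=O(k/M)$.
\end{enumerate}
\end{lemma}

The third lemma is our rounding tool. Let
$\theta(\varphi)=\sqrt{\varphi\log(e/\varphi)}$, an increasing function
on $[0,1]$. Consider an orthogonal sum $X=\bigoplus_\alpha\R^{U_\alpha}$.
Here $U_\alpha$ is a set of density $\varphi_\alpha>0$ in a coordinate
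set whose size is a power of $4$, with orthogonal Hadamard matrix
$H_\alpha$. Vectors in $\R^{U_\alpha}$ are extended by zero.

\begin{lemma}\label{lem:round}
Let $(v_i)_{i\in I}$ be finitely many vectors in $X$ of Euclidean norm at
most $1$, and let $f\in[0,1]^I$. Suppose some disjoint classes in $I$ are
given, and $f$ has an integer sum on each. Then there is $z\in\{0,1\}^I$
with the same class sums such that $v=\sum_i(z_i-f_i)v_i$ satisfies, for
every $\alpha$,
\[
 \|v_\alpha\|_\infty=O\bigl(\sqrt{\log(e/\varphi_\alpha)}\bigr),
 \qquad
 \|H_\alpha v_\alpha\|_\infty=O\bigl(\theta(\varphi_\alpha)\bigr).
\]
\end{lemma}

A summand with $\varphi_\alpha=1$ is called \emph{plain}. On it, the first
bound is the Koml\'os bound. Any coordinate space becomes a plain summand
after padding with zeros.

\subsection{Proof Structure}

Section~\ref{sec:lower} proves the first part of
Proposition~\ref{prop:gap}. For the second part, we fix a subset of the
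columns. Section~\ref{sec:exposed} bounds the number of coordinates on
which this subset cannot cancel errors, and Section~\ref{sec:rounding}
constructs its coloring. Section~\ref{sec:conclusion} proves both
theorems. The three lemmas above are proved in
Appendices~\ref{app:blocks}, \ref{app:labels}, and~\ref{app:round}.

\section{Large Discrepancy from LWE Inputs}\label{sec:lower}

For an LWE input, a coloring can move $F_jx$ only among few residues,
provided the counters keep the LWE errors from accumulating. The random
vectors $w_{\nu c}$ make all these residues far from zero.

\begin{lemma}\label{lem:lossy}
For an LWE input, with probability $1-o(1)$, every coloring $x$ with
$\|Ex\|_\infty\le k^{11}$ satisfies $\|F_jx\|_2^2\ge N_j/400$ for all $j$.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, Lemma~\ref{lem:blocks} holds and all
$|e_{cp}|\le s$. Fix such an input, the blocks, and their assignment to
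nodes. Only the $w_{\nu c}$ remain random. Write $b_c=\bar b_c+\xi_c$,
where $(\xi_c)_p=e_{cp}/q$. Then
$(\bar b_c)_p\equiv\langle\mathbf a_c,\mathbf t_p\rangle/q\pmod1$.

Fix a level $j$. Since $M$ is odd, every $x(\nu c)$ is odd. Summing over
the nodes $\nu$ of depth $j$, we have $\frac12F_jx=h+g(x)+\zeta(x)$, where
\begin{gather*}
 h=\frac12\sum_{\nu,c}\iota_{\beta(\nu)}(\bar b_c+w_{\nu c}),\qquad
 g(x)=\sum_{\nu,c}\frac{x(\nu c)-1}2\,
       \iota_{\beta(\nu)}(\bar b_c+w_{\nu c}),\\
 \zeta(x)=\frac12\sum_{\beta,c}(Ex)_{j,\beta,c}\,\iota_\beta\xi_c.
\end{gather*}
Modulo $\Z^{N_j}$, the contribution of each block to $g(x)$ is determined
by one vector in $\Z_q^s$, namely an integer combination of the
$\mathbf a_c$. Hence $g(x)$ modulo $\Z^{N_j}$ lies in a set $\mathcal G$
that is independent of the $w_{\nu c}$ and has size at most
$q^{srN_j/k}=e^{o(N_j)}$.

Lemma~\ref{lem:blocks}(1), with $\Pi$ consisting of all nodes of depth
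$j-1$, shows that at least $N_j/2$ coordinates are touched. On these
coordinates, the entries of $h$ modulo $1$ are independent, and each is
uniform on two antipodal points. For fixed $g\in\mathcal G$, each such
entry of $h+g$ is at distance at least $1/4$ from $\Z$ with probability
at least $1/2$. By Hoeffding's inequality, at least $N_j/8$ entries have
this property, except with probability $e^{-N_j/16}$. A union bound over
$\mathcal G$ and $j$ gives $\|h+g(x)\|_1\ge N_j/32$ for all $x$ and $j$.

Finally, $\|Ex\|_\infty\le k^{11}$ implies
$\|\zeta(x)\|_1\le rN_jMk^{11}s/q=o(N_j)$. Thus $\|F_jx\|_1\ge N_j/20$,
and Cauchy--Schwarz completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}(1)]
Fix all choices except the mixed rows, so that Lemma~\ref{lem:lossy}
holds. Consider a coloring $x$ on which all other rows have absolute
value at most $L$. Then $\|Ex\|_\infty\le k^{11}$. The entries of
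$H_jF_jx$ are at most $L$ in absolute value and have mean square at least
$1/400$. So a fraction at least $1/(600L^2)$ of them have absolute value
at least $1/40$.

A mixed row therefore has value at least $L/40$ on $x$ with probability
at least $(1200L^2)^{-L}\ge L^{-3L}$. The probability that no mixed row
does so is at most $e^{-n}$. There are only $2^n$ colorings.
\end{proof}

\section{Counting Exposed Coordinates}\label{sec:exposed}

In this section and the next, the input is uniform, and we assume the
conclusions of Lemmas~\ref{lem:blocks} and~\ref{lem:labels}. Fix a
nonempty set $S$ of leaves.

A node is \emph{occupied} if it has a leaf of $S$ below it, or is such a
leaf. A node of depth $1,\ldots,L+1$ is \emph{dense} if at least
$(1-\gamma)M$ of its children are occupied. A node of depth $1,\ldots,L$
is \emph{absorbing} if at least $(1-\gamma)M$ of its children are dense.
Let $V_j$ be the set of coordinates of level $j$ touched by absorbing
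nodes. A coordinate is \emph{exposed} if it is touched by an occupied
node but is not in $V_j$. Let $U_j$ be the set of exposed coordinates,
and let $\varphi_j$ be its density.

Let $a_j$ be the fraction of nodes of depth $j$ that are occupied. Then
$a_0=1$, and $a_j$ is nonincreasing. Let $j_0$ be the first level with
$a_{j_0-1}P_{j_0}<r$, and put $j_0=L+1$ if there is none.
By~\eqref{eq:load}, $j_0\ge2$.

\begin{lemma}\label{lem:exposed}
We have
\[
 \sum_{j<j_0}\sqrt{\varphi_j}=O(B),\qquad
 \sum_{j_0\le j\le L}\sqrt{\varphi_j}=O\bigl(\sqrt{rL/B}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\rho_j$ be the fraction of nodes of depth $j$ that are occupied but
not absorbing. Each such node has at least $\gamma^2M^2$ unoccupied
grandchildren. Therefore
\begin{equation}\label{eq:drop}
 \gamma^2\rho_j\le a_j-a_{j+2}.
\end{equation}

First let $j<j_0$, and put $\Delta_j=1-a_{j+2}/a_{j-1}$. Let $\Pi$ be the
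set of occupied nodes of depth $j-1$. Among their children, the fraction
that are not absorbing is
\[
 \frac{a_{j-1}-a_j+\rho_j}{a_{j-1}}\le\gamma^{-2}\Delta_j.
\]
No absorbing node touches $U_j$. By Lemma~\ref{lem:blocks}(1), either
$\varphi_j<k^{-4}$ or $\min\{\varphi_jk,1\}\le8\gamma^{-2}\Delta_j$. In
all cases,
\begin{equation}\label{eq:early-density}
 \sqrt{\varphi_j}=O\bigl(\Delta_j+\sqrt{\Delta_j/k}+k^{-2}\bigr).
\end{equation}
The definition of $j_0$ gives $a_{j_0-2}\ge r/P_{j_0-1}\ge2^{-2B-2}$. We
use $\Delta_j\le\log(a_{j-1}/a_{j+2})$ for $j\le j_0-4$, and
$\Delta_j\le1$ for the remaining three levels. The logarithms telescope,
so $\sum_{j<j_0}\Delta_j=O(B)$. Summing~\eqref{eq:early-density} gives
$O(B+\sqrt{LB/k}+1)=O(B)$, since $L\le k$.

Now let $j\ge j_0$. Every exposed coordinate is touched by an occupied
node that is not absorbing, so $\varphi_j\le\rho_jP_j$.
By~\eqref{eq:drop} and~\eqref{eq:load},
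\[
 \sum_{j\ge j_0}\rho_j\le2\gamma^{-2}a_{j_0}=O(r/P_{j_0}),
 \qquad
 \sum_{j\ge j_0}P_j=O(P_{j_0}L/B).
\]
The second bound follows from Cauchy--Schwarz.
\end{proof}

\section{Coloring an Arbitrary Subset}\label{sec:rounding}

By~\eqref{eq:row-bound}, every entry of $A$ is at most $1$ in absolute
value. After discarding one leaf if necessary, we may therefore assume
that $|S|$ is even and positive. We apply the definitions of
Section~\ref{sec:exposed} to this set. All vectors indexed by leaves are
now supported on $S$.

\subsection{Switches}

For each coordinate in $V_j$, we construct a move that changes this
coordinate and has almost no effect on the other levels.

For each dense node $\mu$, choose one leaf of $S$ below each occupied
child. Let $h_\mu\in\R^S$ place on these leaves the weights given by
Lemma~\ref{lem:labels}(2). For $p\in V_j$, fix an absorbing node $\nu$ of
depth $j$ that touches $p$. Apply Lemma~\ref{lem:labels}(1) to its dense
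children and to the position of $p$ in $\beta(\nu)$. With the resulting
integers $x_c$, define the \emph{switch}
\[
 g_{jp}=\sum_cx_ch_{\nu c}.
\]

\begin{lemma}\label{lem:switch}
Every switch $g=g_{jp}$ has the following properties.
\begin{enumerate}
\item The sum $g(\mu)$ is zero if $\mu$ has depth at most $j$, and is an
integer if $\mu$ has depth $j+1$.
\item $\|g\|_1=O(k^3)$ and $\|g\|_\infty=O(k^3/M)$.
\item $F_jg=\epsilon\mathbf e_p$, and $F_ig=0$ for $i<j$ and for $i=j+1$.
\item $\|F_ig\|_2\le k^{-21}$ for $i\ge j+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g(\nu c)=x_c$ and $\sum_cx_c=0$, which gives (1). The size
bounds in Lemma~\ref{lem:labels} give (2), and also
$\|g\|_2^2=O(k^6/M)$. The matrix $F_i$ sees only sums at depth $i+1$, so
(3) follows from (1) and the two label identities.

For $i\ge j+2$, the leaves in the support of $g$ lie below distinct nodes
of depth $i$ in one branch. By Lemma~\ref{lem:blocks}(2), each coordinate
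is touched by at most four of these nodes. Hence
$\|F_ig\|_2^2\le4k\|g\|_2^2=O(k^{-43})$.
\end{proof}

For $u\in\R^S$, define the \emph{response}
\[
 Ru=-\epsilon^{-1}\sum_{j=1}^L\sum_{p\in V_j}(F_ju)_p\,g_{jp}.
\]
The vector $F_ju$ is supported on $U_j\cup V_j$, and the response cancels
its part on $V_j$. Thus
\begin{equation}\label{eq:response}
 F_j(u+Ru)=(F_ju)|_{U_j}+D_ju,
\end{equation}
where the linear map $D_j$ collects the effect on level $j$ of the
switches of levels at most $j-2$. If $\|u\|_1\le1$, the coefficients of
the switches in $Ru$ have absolute sum at most $Lk/\epsilon\le2k^4$.
Lemma~\ref{lem:switch} then gives
\begin{equation}\label{eq:column-norms}
 \|F_ju\|_2\le\sqrt k,\qquad
 \|D_ju\|_2\le2k^{-17},\qquad
 \|E(u+Ru)\|_2=O(k^8).
\end{equation}

\subsection{The rounding procedure}

Start from $y=\frac12\ones\in[0,1]^S$, whose sum at the root is an
integer. We perform stages $i=0,\ldots,L+1$. Stage $i$ preserves all sums
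at depth at most $i$ and makes all sums at depth $i+1$ integers. At the
end, $y\in\{0,1\}^S$.

\paragraph{Lifting a change of sum.}
Put $K=4(L+2)$. A node is \emph{large} if it has at least $K$ leaves of
$S$ below it. Dense nodes are large. At the start of stage $i$, consider a
node $\mu$ of depth $i+1$ for which $y(\mu)$ has fractional part
$f_\mu>0$. We choose a probability vector $d_\mu$ on at most $K$ leaves
of $S$ below $\mu$, along which $y(\mu)$ will move to a neighboring
integer.

If $\mu$ is large, take $d_\mu$ uniform on any $K$ of these leaves.
Otherwise, choose $d_\mu$ with
\[
 (d_\mu)_\ell\le
 \min\Bigl\{\frac{y_\ell}{f_\mu},\frac{1-y_\ell}{1-f_\mu}\Bigr\}
\]
for every leaf $\ell\in S$ below $\mu$. This is possible because the
right-hand sides sum to at least $1$. Indeed, their sum is concave on the
section of the cube with the given value of $y(\mu)$, and equals $1$ at
each vertex of this section. In this case, both $y-f_\mu d_\mu$ and
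$y+(1-f_\mu)d_\mu$ lie in the cube.

\paragraph{Near and far levels.}
Stage $i$ is \emph{early} if $i\le j_0-3$, and \emph{late} otherwise.
Consider a level $j\ge i$. It is \emph{near} to an early stage $i$ if
$j\le\min\{i+B+2,j_0-1\}$, and near to a late stage $i$ if $j\le i+1$.
Otherwise it is \emph{far}. There are at most $c_i$ near levels, where
$c_i=B+3$ for an early stage and $c_i=2$ for a late stage.

\begin{lemma}\label{lem:far}
If level $j$ is far from stage $i$, then the vectors $F_jd_\mu$ of this
stage are all supported in one set $W_{ij}$ of density at most $k^{-20}$.
\end{lemma}

\begin{proof}
There are at most $a_{i+1}T_{i+1}$ vectors $d_\mu$, so the union of the
supports has density at most
\[
 Ka_{i+1}T_{i+1}k/N_j=Ka_{i+1}P_jM^{-(j-i-1)}.
\]
If $j\ge i+B+3$, this is at most $K2^{2B+2}M^{-B-2}$. If the stage is
late, then $i+1\ge j_0-1$ and $j\ge i+2\ge j_0$. Thus
$a_{i+1}P_j\le4r$, and the density is at most $4Kr/M$. In the remaining
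case, the stage is early and $j\ge j_0$. The number of occupied nodes does
not decrease with the depth, so
$a_{i+1}T_{i+1}\le a_{j_0-1}T_{j_0-1}$. The density is again at most
$4Kr/M$. All these bounds are below $k^{-20}$.
\end{proof}

\paragraph{First step of stage $i$.}
Associate with each $\mu$ the vector whose components are:
\begin{itemize}
\item $(kc_i)^{-1/2}(F_jd_\mu)|_{U_j}\in\R^{U_j}$ for each near level $j$;
\item $k^{-1}(F_jd_\mu)|_{U_j}\in\R^{W_{ij}}$ for each far level $j$;
\item a plain component consisting of $k^{-1}F_jd_\mu$ and
$k^{16}H_jD_jd_\mu$ for all $j$, together with
$k^{-8}E(d_\mu+Rd_\mu)$.
\end{itemize}
Empty summands are omitted. By~\eqref{eq:column-norms} and $L\le k$, these
vectors have norm $O(1)$. Apply Lemma~\ref{lem:round} to the fractional
parts $f_\mu$, with siblings forming the classes. The class sums are
integers because the sums at depth $i$ are integers. With the resulting
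$z_\mu\in\{0,1\}$, add
\[
 u_i=\sum_\mu(z_\mu-f_\mu)d_\mu
\]
to $y$. This makes the sums at depth $i+1$ integers and preserves those at
smaller depth. In particular, $F_ju_i=0$ for $j<i$. The lemma gives
\begin{equation}\label{eq:main-error}
 \bigl\|H_j\bigl((F_ju_i)|_{U_j}\bigr)\bigr\|_\infty=
 \begin{cases}
 O\bigl(\sqrt{kc_i}\,\theta(\varphi_j)\bigr)&\text{if $j$ is near},\\
 O(k^{-8})&\text{if $j$ is far},
 \end{cases}
\end{equation}
and, for every $j$,
\begin{equation}\label{eq:side-error}
 \|F_ju_i\|_\infty=O(k),\qquad
 \|H_jD_ju_i\|_\infty=O(k^{-16}),\qquad
 \|E(u_i+Ru_i)\|_\infty=O(k^8).
\end{equation}

\paragraph{Second step of stage $i$.}
This step is performed only for $1\le i\le L$. For $p\in V_i$, put
\[
 \alpha_p=-\epsilon^{-1}\bigl(F_i(u_0+\cdots+u_i)\bigr)_p.
\]
By~\eqref{eq:side-error}, $|\alpha_p|=O(k^4)$. Associate with $p$ the plain
vector consisting of $k^2H_jF_jg_{ip}$ for all $j$ and $k^{-4}Eg_{ip}$. It
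has norm $O(1)$ by Lemma~\ref{lem:switch}. Lemma~\ref{lem:round}, with no
classes, rounds the $\alpha_p$ to integers $\alpha'_p$ with
$|\alpha'_p-\alpha_p|\le1$. The vector
$v_i=\sum_p(\alpha'_p-\alpha_p)g_{ip}$ satisfies
\begin{equation}\label{eq:switch-error}
 \|H_jF_jv_i\|_\infty=O(k^{-2})\quad\text{for all }j,\qquad
 \|Ev_i\|_\infty=O(k^4).
\end{equation}
Add $\sum_p\alpha'_pg_{ip}$ to $y$. By Lemma~\ref{lem:switch}(1), all sums
at depth at most $i+1$ remain integers.

\paragraph{Staying in the cube.}
Fix a leaf. As long as its ancestor of depth $i+1$ is large, each first
step moves it by at most $1/K$. These moves total at most $1/4$. The leaf
belongs to at most $Lk$ switches, and these move it by a total of at most
$Lk\cdot O(k^4)\cdot O(k^3/M)=o(1)$. Once its ancestor is no longer large,
it is moved only by vectors $d_\mu$ chosen to keep it in $[0,1]$. Hence
$y$ stays in the cube throughout.

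\subsection{The total error}

\begin{proof}[Proof of Proposition~\ref{prop:gap}(2)]
Let $x=2y-\ones$ be the final coloring of $S$. Since $F_ju_i=0$ for $i>j$,
the coefficients $\alpha_p$ are exactly those of the response to
$\sum_iu_i$. Therefore
\[
 \frac x2=\sum_{i=0}^{L+1}(u_i+Ru_i)+\sum_{i=1}^Lv_i.
\]
We insert this into~\eqref{eq:row-bound} and use~\eqref{eq:response}.
By~\eqref{eq:main-error}--\eqref{eq:switch-error}, the counters, the far
levels, the maps $D_j$, and the vectors $v_i$ contribute $O(1)$ in total.

It remains to count the near pairs. A level is near to at most $B+3$
early stages, and this happens only for $j<j_0$. It is near to at most
two late stages. Also
$\theta(\varphi)=O\bigl(\sqrt{\log k}\,(\sqrt\varphi+k^{-2})\bigr)$.
Lemma~\ref{lem:exposed} now gives
\[
\begin{aligned}
 \|A_Sx\|_\infty
 &=O\bigl(\sqrt{k\log k}\bigr)
   \Bigl(1+B^{3/2}\sum_{j<j_0}\sqrt{\varphi_j}
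          +\sum_{j\ge j_0}\sqrt{\varphi_j}\Bigr)\\
 &=O\bigl(\sqrt{k\log k}\bigr)\bigl(B^{5/2}+\sqrt{rL/B}\bigr)
  =O\bigl(\sqrt s\,L^{5/12}\log^{7/2}s\bigr).
\end{aligned}
\]
The set $S$ was arbitrary, which proves the bound on $\herdisc(A)$.
\end{proof}

\section{Hardness and the Semidefinite Gap}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eta>0$ with $\frac7{12}(1-\eta)-\frac12>c$, and put
$L=\lceil s^{1-\eta}\rceil$. For large $s$, we have
$\log n=O(L\log s)\le s$ and
\[
 (\log n)^c\sqrt s\,L^{5/12}\log^4s<L/40.
\]
Suppose an algorithm performs one of the two tasks. Run it on the output
of Algorithm~\ref{alg:reduction}. Accept if the coloring it finds has
discrepancy below $L/40$, or if the number it outputs is below $L/40$. By
Proposition~\ref{prop:gap}, a uniform input is accepted with probability
at least $2/3-o(1)$, and an LWE input with probability at most $1/3+o(1)$.
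The running time is $2^{O(L\log s)}$.

We finish by the usual hybrid argument over the $k$ secrets. Given $M$
challenge pairs $(\mathbf a_c,\cdot)$, choose $p\in[k]$ uniformly. Put the
challenge values, divided by $q$, in coordinate $p$ of the $b_c$. Fill the
earlier coordinates with LWE values for fresh secrets, and the later ones
with uniform values. The resulting test distinguishes LWE samples from
uniform pairs with advantage $\Omega(1/k)$. It uses $M=s^{O(1)}$ samples
and time at most $2^{s^{1-\eta/2}}$, contradicting
Hypothesis~\ref{hyp:lwe}.
\end{proof}

The second theorem uses the same parity obstruction without labels. It
rests on the fact that three unit vectors can sum to zero, while three
signs cannot.

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
Index the columns by the leaves of a complete ternary tree of depth $L$.
Given signs $\sigma_\nu$ on the nodes, define a row $a$ by
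\[
 \langle a,x\rangle=\sum_{j=1}^LZ_j,\qquad
 Z_j=3^{-j/2}\sum_{\operatorname{depth}\nu=j}\sigma_\nu x(\nu).
\]
Choose $n^4$ rows independently, with uniform signs. For a fixed coloring,
every $x(\nu)$ is odd. Thus the $Z_j$ are independent and symmetric, with
$\E Z_j^2\ge1$ and $\E Z_j^4\le3(\E Z_j^2)^2$. The Paley--Zygmund
inequality gives $\Pr[Z_j\ge1/2]\ge3/32>1/27$. A row therefore has value
at least $L/2$ with probability at least $n^{-3}$. Since $2^ne^{-n}<1$,
some choice of rows gives $\disc(A)\ge L/2$.

For the vector bound, let $\delta(\ell,\ell')=3^{-i}$ when the distinct
leaves $\ell,\ell'$ have their last common ancestor at depth $i$. This is
an ultrametric, and every row satisfies
\[
 |a_\ell|\le2,\qquad|a_\ell-a_{\ell'}|\le3\sqrt{\delta(\ell,\ell')}.
\]
The first inequality handles a single column, so let $|S|\ge2$. Join each
$\ell\in S$ to a nearest other leaf of $S$, at distance $\delta_\ell$.
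The largest subtree containing $\ell$ and no other leaf of $S$ holds a
fraction $\delta_\ell/3$ of all leaves. These subtrees are disjoint, so
the edges have total length at most $3$.

Delete edges as long as no vertex becomes isolated. What remains is a
disjoint union of stars. Split the vertices of each star into groups of
size two or three. The diameter of a group is at most the longest edge
from one of its noncentral members to the center. Hence the diameters sum
to at most $3$. Give each group $G$ unit vectors $u_\ell$ summing to zero,
using mutually orthogonal planes for different groups. Choosing
$\ell_G\in G$, we obtain
\[
 \Bigl\|\sum_{\ell\in S}a_\ell u_\ell\Bigr\|_2^2
 =\sum_G\Bigl\|\sum_{\ell\in G}(a_\ell-a_{\ell_G})u_\ell\Bigr\|_2^2
 \le36\sum_G\operatorname{diam}G\le108<11^2.\qedhere
\]
\end{proof}

\paragraph{AI methodology.}
This paper was written by an AI model. Its proofs have not been checked
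by a referee or a proof assistant.

\appendix

\section{Proof of the Block Lemma}\label{app:blocks}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
For (1), passing to a subset of $U$ lets us assume
$k^{-4}\le\varphi\le1/k$. There are at most $(ek^4)^{|U|}$ sets of a given
size in this range.

A random block meets $U$ with probability at least
$1-e^{-\varphi k}\ge\varphi k/2$. The expected number of blocks meeting
$U$ is thus at least $r|U|/2$. By the Chernoff bound, at least a fraction
$\varphi k/4$ of the blocks meet $U$, except with probability
$e^{-r|U|/16}$. Since $r/\log k\to\infty$, this holds for all $U$ and $j$
with probability $1-o(1)$.

Fix such blocks. The $aT_j$ children of $\Pi$ touch $U$ independently,
each with probability at least $\varphi k/4$. So (1) fails for the pair
$(\Pi,U)$ with probability at most $e^{-Y/32}$, where
\[
 Y=\varphi k\,aT_j=|U|\,aP_j\ge\max\{r|U|,\ k^{-3}aT_j\}.
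\]
There are $e^{o(Y)}$ sets $U$ of the given size. For $j=1$, there is one
choice of $\Pi$. For $j\ge2$, we have $a\ge2^{-2B-2}$, so the number of
sets $\Pi$ of the given size is at most
\[
 (e/a)^{aT_j/M}=e^{O(BaT_j/M)}=e^{o(Y)}.
\]
Finally, $Y\ge N_j/k^4$ is far larger than the logarithm of the number of
choices of $j$ and of the two sizes. A union bound proves (1).

For (2), the number of blocks containing a given coordinate is binomial
with mean $r\ge1$, so its fifth moment is $O(r^5)$. Five given nodes
therefore all touch this coordinate with probability $O((k/N_j)^5)$. The
expected number of violations at level $j$ is at most
\[
 N_jT\cdot O\bigl((M^{j-1}k/N_j)^5\bigr)=O\bigl(N_jT(P_j/T)^5\bigr).
\]
As $N_j\le T^2$ and $P_j\le T^{1/10}$, this is $O(T^{-3/2})$. Summing over
$j$ proves (2).
\end{proof}

\section{Proof of the Label Lemma}\label{app:labels}

The idea is to show that the labels in any large set have no large Fourier
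coefficient away from the origin. Both conclusions follow from this.

\begin{proof}[Proof of Lemma~\ref{lem:labels}]
Fix $\nu$. For a uniform input, the labels $f_c=f_{\nu c}$ are independent
and uniform on $(q^{-1}\Z\cap[-1,1))^k$. Let $\Omega=[-q/2,q/2]^k$, and
write $\chi(\omega)=\E e^{2\pi i\langle\omega,f_c\rangle}$ for
$\omega\in\Omega$.

The factor of $\chi$ in coordinate $p$ has absolute value
$|\sin(2\pi\omega_p)|/|2q\sin(\pi\omega_p/q)|$. This is at most $1/2$ for
$|\omega_p|\ge1/2$. For $|\omega_p|\le1/2$, it is at most
$1-c_1\omega_p^2$ for an absolute $c_1>0$. Consequently, there is an
absolute $\gamma>0$ with $|\chi(\omega)|\le1-4\gamma$ whenever
$\|\omega\|_2\ge1/10$.

Let $\chi_\Gamma$ be the average of $e^{2\pi i\langle\omega,f_c\rangle}$
over $c\in\Gamma$. Apply Hoeffding's inequality on a net of $\Omega$ of
size $(qk)^{O(k)}$, and use that all these functions are
$2\pi\sqrt k$-Lipschitz. Except with probability $e^{-\sqrt M}$, we have
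$|\chi_{[M]}-\chi|\le\gamma$ on $\Omega$. There are $e^{O(L\log k)}$
nodes, so this holds for all of them with probability $1-o(1)$. Deleting
at most $\gamma M$ labels changes the average by at most $2\gamma$. Thus,
for every admissible $\Gamma$,
\begin{equation}\label{eq:fourier}
 |\chi_\Gamma(\omega)|\le1-\gamma
 \qquad(\omega\in\Omega,\ \|\omega\|_2\ge1/10).
\end{equation}

For (1), put $t=k^2/2$, and draw $c_1,c_1',\ldots,c_t,c_t'$ independently
and uniformly from $\Gamma$. Fourier inversion on $q^{-1}\Z^k$ gives
\[
 q^k\Pr\Bigl[\sum_{i=1}^t(f_{c_i}-f_{c_i'})=\epsilon\mathbf e_p\Bigr]
 =\int_\Omega|\chi_\Gamma(\omega)|^{2t}\cos(2\pi\epsilon\omega_p)\,d\omega.
\]
The integrand is nonnegative for $\|\omega\|_2<1/10$, and is at least
$1/2$ for $\|\omega\|_\infty\le1/(100kt)$. By~\eqref{eq:fourier}, the
integral is at least
\[
 \tfrac12(50kt)^{-k}-q^k(1-\gamma)^{k^2}>0.
\]
Any outcome in the event supplies the vector $x$.

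For (2), let $\bar f$ and $\Sigma$ be the mean and covariance of the labels
in $\Gamma$. Since
$1-|\chi_\Gamma(\omega)|^2\le4\pi^2\omega^{\mathsf T}\Sigma\omega$,
inequality~\eqref{eq:fourier} on the sphere $\|\omega\|_2=1/10$ gives
$\|\Sigma^{-1}\|_{\mathrm{op}}=O(1)$. The weights
\[
 h_c=\frac{1-\langle f_c-\bar f,\Sigma^{-1}\bar f\rangle}{|\Gamma|}
\]
sum to $1$, satisfy $\sum_ch_cf_c=\bar f-\Sigma\Sigma^{-1}\bar f=0$, and
are $O(k/M)$ in absolute value.
\end{proof}

\section{Proof of the Rounding Lemma}\label{app:round}

We use the following case of the signing criterion of Guo, Fang, and
Lu~\cite[Corollary~2.3]{GFL26a}. Let $\mathcal K\subset\R^d$ be bounded,
open, convex, and symmetric about the origin. Suppose a Lipschitz
probability density $\rho$ on $\R^d$ vanishes outside $\mathcal K$ and
satisfies $\int|\partial_u\rho|\le\kappa\|u\|_2$ for all $u$. Then every
finite family of vectors of norm at most $1/(3\kappa)$ has a signed sum in
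$\mathcal K$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We first construct a density on one summand $\R^U$ of density $\varphi$.
Let $\mathcal A$ be the list consisting of the standard basis vectors and
the rows of the Hadamard matrix, restricted to $U$ and divided by
$\sqrt\varphi$. These are unit vectors, and
$\sum_{a\in\mathcal A}aa^{\mathsf T}=(1+1/\varphi)I$. Put
$\lambda=\sqrt{2\log(8/\varphi)}$ and
\[
 \mathcal K_U=\{z:|\langle a,z\rangle|<2\lambda
   \text{ for all }a\in\mathcal A\}.
\]
Let $\psi(t)$ equal $1$ for $|t|\le1$, equal $\cos^2(\pi(|t|-1)/2)$ for
$1\le|t|\le2$, and vanish elsewhere. It is even and log-concave, and has a
Lipschitz derivative. Define the probability density
\[
 \rho(z)\propto e^{-\|z\|_2^2/2}
 \prod_{a\in\mathcal A}\psi(\langle a,z\rangle/\lambda).
\]

Let $\rho_a$ be the normalized density with the factor for $a$ omitted. By
Pr\'ekopa's theorem, the law of $\langle a,z\rangle$ under $\rho_a$ has
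density $e^{-t^2/2}$ times an even log-concave function. The latter is
nonincreasing in $|t|$, so
\[
 \Pr_{\rho_a}[|\langle a,z\rangle|>\lambda]
 \le2e^{-\lambda^2/2}=\varphi/4.
\]
The function $\psi\cdot(-\log\psi)''$ equals $\pi^2/2$ for $1<|t|<2$ and
vanishes for $|t|<1$. Hence
\[
 \E_\rho\bigl[(-\log\psi)''(\langle a,z\rangle/\lambda)\bigr]
 \le\frac{(\pi^2/2)(\varphi/4)}{3/4}\le2\varphi.
\]
With $V=-\log\rho$ and $\lambda^2>4$, this gives
\[
 \E_\rho\nabla^2V\preceq
 \bigl(1+2\varphi(1+1/\varphi)\lambda^{-2}\bigr)I\preceq2I.
\]

Now take the product of these densities over all summands. We again call
it $\rho=e^{-V}$. It is supported on the product $\mathcal K$ of the sets
$\mathcal K_U$, and still satisfies $\E_\rho\nabla^2V\preceq2I$. Its
gradient is Lipschitz and compactly supported, so
$\int\partial_u^2\rho=0$. Therefore
\[
 \Bigl(\int|\partial_u\rho|\Bigr)^2
 \le\E_\rho(\partial_uV)^2=\E_\rho\,\partial_u^2V\le2\|u\|_2^2.
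\]
By the criterion, every finite family of vectors of norm at most $2$ has a
signed sum in $9\mathcal K$.

It remains to round $f$. First suppose its entries are multiples of
$2^{-t}$, with $t\ge1$. In each class, an even number of entries are odd
multiples of $2^{-t}$. Pair these entries within each class, and associate
the vector $v_i-v_{i'}$ with the pair $(i,i')$. Associate $v_i$ with each
such entry outside the classes. Sign these vectors so that their sum lies
in $9\mathcal K$, and change the corresponding entries of $f$ by
$\pm2^{-t}$. The entries become multiples of $2^{-t+1}$ in $[0,1]$, the
class sums are preserved, and the error lies in $9\cdot2^{-t}\mathcal K$.
Repeating this gives $z\in\{0,1\}^I$ with total error in $9\mathcal K$.

The points of $[0,1]^I$ with the given class sums form a polytope with
vertices in $\{0,1\}^I$. Dyadic points are dense in it, so a general $f$
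follows by taking a limit. Membership in the closure of $9\mathcal K$
gives $\|v_\alpha\|_\infty\le18\lambda_\alpha$ and
$\|H_\alpha v_\alpha\|_\infty\le18\lambda_\alpha\sqrt{\varphi_\alpha}$,
which are the required bounds.
\end{proof}

\end{document}
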